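# Goursat Flags on Closed Parallelizable Manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Goursat flag is generated by a rank-2 distribution whose consecutive Lie squares grow in rank by exactly one. In dimensions 3 and 4 these are the contact and Engel structures, whose existence on closed manifolds is understood. From dimension 5 on, the Goursat condition is no longer open. We prove that a closed manifold of any such dimension carries an orientable Goursat flag if and only if it is parallelizable, and that every homotopy class of framings is realized. The flags are induced by sections of a tower of Cartan prolongations built over a transversely contact foliation.

*Key words:* Goursat distribution; Cartan prolongation; h-principle; round handle

*2020 Mathematics Subject Classification:* 58A30; 58A17; 57R17; 57R30

## 1 Introduction and main theorem

The purpose of this paper is to decide which closed manifolds carry an orientable Goursat flag. We first recall these objects and what is known about their existence.

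**Definition 1.** A rank-2 distribution $D$ on an $n$-manifold $M$ is a *Goursat distribution* when its consecutive Lie squares
$$D=D^{n-2}\subset D^{n-3}\subset\dots\subset D^0=TM,\qquad D^{j-1}=[D^j,D^j],$$
have ranks $2,3,\dots,n$ at every point. For $n\ge4$ the Cauchy characteristic of $[D,D]$ is a line field in $D$. Together with the $D^j$ it forms the *complete flag* of $D$. The flag is *orientable* when all its members are.

The local theory goes back to Engel, von Weber and Cartan. At a generic point $D$ is the canonical system on a jet space of functions of one variable. Singular points appear in dimension 5, as Giaro, Kumpera and Ruiz found [11]. Montgomery and Zhitomirskii [20] showed that every Goursat germ occurs in the tower of Cartan prolongations of a surface. They also proved a global stability theorem of Gray type.

An orientable complete flag trivializes $TM$, and the existence problem asks whether this is the only obstruction. For $n=3$ it is, by the work of Martinet [16] and Lutz [15]. For $n=4$, Vogel [24] proved that every parallelizable 4-manifold has an Engel structure. Casals, Pérez, del Pino and Presas [6] then realized every homotopy class of complete flags.

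These results concern open conditions. So do the recent existence theorems for other kinds of distributions [1, 14, 17]. For $n\ge5$, however, the second Lie square of a generic plane field has rank 5, and a Goursat distribution has to solve a system of differential equations. The closed examples known to us are circle bundles obtained by prolongation and quotients of explicit models. We know of no general existence theorem for closed manifolds in any dimension above four.

**Theorem 1 (main theorem).** *Let $M$ be a closed manifold of dimension $n\ge5$ with a framing $V_1,\dots,V_n$. Then $M$ carries a smooth Goursat distribution whose complete flag is homotopic to*
$$(V_1)\subset(V_1,V_2)\subset\dots\subset TM.$$

Together with [24] this gives

**Corollary 1.** *A closed manifold of dimension at least 4 carries an orientable Goursat flag if and only if it is parallelizable.*

For instance, $S^2\times S^3$, $S^7$ and all compact Lie groups of dimension at least 5 carry Goursat flags. Singular points are allowed, as in Definition 1, and our flags do have them. We make no claim about flags without singular points.

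The proof has three stages. We construct a transversely contact foliation of codimension 3. We then modify it so that its leaves immerse in $\mathbb R^{n-3}$ away from certain submanifolds, called walls. Finally, a large multiple of this immersion is read as a system of angles in the prolongation tower and is corrected near the walls.

Several ideas are borrowed. Round handles with contact levels are the basis of [24], and fast rotation of one angle is used in [6]. Overtwisted discs were used to make the leaves of a 4-dimensional foliated manifold contact in [5], and plugs with closed orbits go back to Wilson [25]. The first stage follows the schemes of Thurston [23] and Eliashberg–Mishachev [9]. See [21] for the related Mather–Thurston theory of contactomorphisms.

Theorem 1 is proved in Section 4. Three auxiliary statements are proved in the appendices.

## 2 Cartan prolongations over foliations produce Goursat flags

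Throughout, $k=n-3\ge2$, $\Sigma=S^{k-1}$, and everything is $C^\infty$. A *modification* is a change on a compact set. Homotopies between objects that agree outside a compact set are compactly supported.

### 2.1 Contact triples

A *triple* is a system $\varepsilon=(\alpha,\beta_1,\beta_2)$ of pointwise independent 1-forms. It is *contact* when
$$d\alpha\equiv c\,\beta_1\wedge\beta_2\pmod\alpha$$
for a positive function $c$. Then $F=\ker\varepsilon$ is the Cauchy characteristic of $\ker\alpha$. It is therefore a foliation whose local leaf spaces are contact 3-manifolds. The pullback of a contact triple is contact whenever it is a triple.

We write $e=(dz-y\,dx,\,dx,\,dy)$ for the standard triple on $\mathbb R^3$ and for its pullbacks to products. Two contact triples with the same cooriented $\ker\alpha$ differ by a *gauge*, that is, by a map to a matrix group homotopy equivalent to $SO(2)$.

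**Proposition 1.** *Every triple on a closed manifold of dimension at least 5 is homotopic to a contact triple.*

This contact version of a theorem of Thurston is proved in Appendix A.

### 2.2 The tower over a foliation

Let $E_0$ be a contact structure on $Y=Y^{(0)}$. Define $Y^{(i+1)}$ as the circle bundle of rays in $E_i$, and define $E_{i+1}$ at a ray as the preimage of the line it spans. This is the oriented Cartan prolongation, and $E_k$ is a Goursat distribution on the $n$-manifold $Y^{(k)}$ [4, 20]. A frame $A_i,B_i$ of $E_i$ gives an angle $\theta_{i+1}$ and a frame
$$A_{i+1}=\cos\theta_{i+1}\,A_i+\sin\theta_{i+1}\,B_i,\qquad B_{i+1}=\partial_{\theta_{i+1}}.\tag{1}$$

Now let $\varepsilon$ be a contact triple on the closed manifold $M$. Contactomorphisms prolong, so the towers of the local leaf spaces pull back to one bundle over $M$. This bundle is $M\times T^k$. To trivialize it, start with the frame dual to $\beta_1,\beta_2$. At each step take $B_{i+1}=\partial_{\theta_{i+1}}$, and take for $A_{i+1}$ any section of the pullback of $E_{i+1}$ that projects to $\cos\theta_{i+1}A_i+\sin\theta_{i+1}B_i$. These choices form a convex set.

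Pass to $M\times\mathbb R^k$. The fibres of the local submersions to $Y^{(k)}$ are tangent to the graphs of linear maps
$$v_{m,\theta}:F_m\to\mathbb R^k.$$
These maps are periodic in $\theta$, hence uniformly bounded. For $\vartheta:M\to\mathbb R^k$ put
$$\nabla\vartheta=d\vartheta|_F-v_{\,\cdot\,,\vartheta}.$$

A pair $(\varepsilon,\gamma)$, with $\gamma:F\to\mathbb R^k$ a fibrewise isomorphism, is regarded as a coframe by extending $\gamma$ in any way. If $R,A,B,C_1,\dots,C_k$ is the dual frame, the *flag of the coframe* is the one spanned successively by
$$C_k,\ A,\ C_{k-1},\dots,C_1,\ B,\ R.$$

**Lemma 1.** *If $\nabla\vartheta$ is everywhere invertible, then $M$ carries a Goursat distribution whose complete flag is homotopic to the flag of $(\varepsilon,\nabla\vartheta)$.*

*Proof.* The graph of $\vartheta$, followed by the local submersions, gives local diffeomorphisms from $M$ to $Y^{(k)}$. The pullbacks of $E_k$ agree on overlaps.

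The complete flag of $E_k$ defines a flag in the normal bundle of the foliation of $M\times\mathbb R^k$. This bundle is trivialized by $(\varepsilon,d\theta-v)$. Along $\theta=0$ the flag is spanned successively by $B_k$, $A_k$ and lifts of $B_{k-1},\dots,B_0,R$, where $A_k$ is a lift of $A_0$. This frame differs from the one listed above by a unipotent matrix. Since $\mathbb R^k$ is contractible, the claim follows. ∎

The lemma remains true if the trivialization is changed by fibrewise diffeomorphisms isotopic to the identity.

### 2.3 Known theorems to be used

We state (T2) and (T3) for triples. They follow from the usual formulations by homotopy lifting.

**(T1)** (Smale–Hirsch; see [10].) Consider pairs $(f,\gamma)$ consisting of a map from a subset of $\mathbb R^k$ to $\mathbb R^k$ and a field of invertible matrices. Call a pair *holonomic* where $\gamma=df$. Let $P\subset\mathbb R^k$ be a $k$-ball, or a cube or sphere of smaller dimension. Any compact family of pairs can be deformed to be holonomic near $P$. This holds relative to a closed set of parameters near which the family is already holonomic. If $\dim P<k$, it also holds relative to $\partial P$, provided the family is holonomic near $\partial P$.

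**(T2)** (Eliashberg [7]; see [3, Theorems 1.1 and 1.2].)

(a) A triple on a 3-manifold that is contact near a closed set is homotopic, relative to that set, to a contact triple.

(b) Consider a path of triples on a compact connected 3-manifold $Q$ that is contact near the ends of the path. Suppose that near $\partial Q$ and near a fixed interior disc all its members are contact and define the same contact structure, for which the disc is overtwisted. Then the path is homotopic, relative to these data, to a path of contact triples.

**(T3)** (McDuff [18]; see [10].) On a 4-manifold, every triple and every path of triples can be deformed to a contact one, relative to a closed set near which it is already contact.

**(T4)** (Asimov [2].) Attach a 1-handle and a 2-handle disjointly to $N^3\times[0,1]$, with orientable result. If a foot of the first lies in the same component as the attaching circle of the second, the two together form one round handle $S^1\times D^1\times D^2$. (Drag a finger of the attaching circle over the 1-handle. The result is a round handle with its circle factor cut into two arcs.)

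**(T5)** (Eliashberg–Mishachev [8].) Every epimorphism $TM\to\mathbb R^3$ is homotopic to the regularized differential of a wrinkled map $g:M\to\mathbb R^3$. Such a map is a submersion off finitely many disjoint 3-balls. Near each of them it is equivalent to
$$(y,z,x)\mapsto\bigl(y,\ z^3+3(|y|^2-1)z+Q(x)\bigr),\qquad y\in\mathbb R^2,\ x\in\mathbb R^k,\ Q=\sum\pm x_i^2,$$
near $\Delta=\{|y|^2+z^2\le1,\ x=0\}$. Regularizing means increasing the $z$-derivative of the last component near $\Delta$ until it is positive along $x=0$.

**(T6)** (Thurston [23]; see [19, Theorem 1.1].) A 2-plane field on a 4-manifold that is integrable near a closed set is homotopic, relative to that set, to a foliation.

**(T7)** (Rybicki [22].) For a connected cooriented contact manifold, the identity component of the group of compactly supported contactomorphisms is simple, and its universal covering group is perfect.

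## 3 Walls and plugs

If $df|_F$ were invertible for some $f:M\to\mathbb R^k$, Lemma 1 would apply to $Tf$ for large $T$. On a closed manifold no such $f$ exists. We now describe degeneracies that can be tolerated.

### 3.1 Linear models

A *model* $(X,h)$ is one of the four pairs $\pm(X_1,h_1)$, $\pm(X_2,h_2)$, where
$$X_1=x\partial_x+\sqrt2\,y\partial_y+(1+\sqrt2)z\partial_z,\qquad h_1=x^2+y^2+z^2,$$
$$X_2=-x\partial_x+2y\partial_y+z\partial_z,\qquad h_2=-x^2+y^2+z^2.$$
Each $X$ is a contact field, and $Xh>0$ off the origin. Let $U$ be a neighbourhood of the origin and let $\tau\in S^1$. Then
$$\varepsilon_X=e-e(X)\,d\tau$$
is a contact triple on $U\times S^1$. Its kernel is spanned by $Z=\partial_\tau+X$.

Use the angles (1), starting from $A_0=\partial_x+y\partial_z$ and $B_0=\partial_y$. Write the prolongation of $X$ as $X+v$, where $v=\sum v_j\partial_{\theta_j}$.

**Lemma 2.** *The field $v$ depends on $\theta$ only. For every large integer $N$ there are new coordinates*
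$$\Phi_j=\frac{\theta_j}{2\pi N}+\bigl(\text{a }4\pi N\text{-periodic function of }\theta_1,\dots,\theta_j\bigr),\qquad \frac{\partial\Phi_j}{\partial\theta_j}>0,$$
*such that, after renaming them $\theta_j$,*
$$(-1)^m v_j>0\quad\text{on every hyperplane }\theta_j=m,\ m\in\mathbb Z.\tag{2}$$

The proof is given in Appendix C.

### 3.2 Definition of walls

**Definition 2.** Let $\varepsilon$ be a contact triple and let $f:M\to\mathbb R^k$. The pair $(\varepsilon,f)$ is *immersive up to walls* if $df|_F$ is invertible off finitely many disjoint submanifolds, the *walls*, of the following kind. Each is $\{0\}\times S^1\times\Sigma$ in a neighbourhood $U\times S^1\times\Sigma$ on which, for some model,

⋆ $\varepsilon=\varepsilon_X$;

⋆⋆ $f(p,\tau,u)=\sigma(u)+h(p)\nu(u)$, where $\sigma:\Sigma\to\mathbb R^k$ is an immersion with unit normal $\nu$.

Near a wall $df(Z)=(Xh)\nu$. Replacing $Xh$ near the origin by a positive function turns $(\varepsilon,df|_F)$ into a coframe. We call it the *coframe of the pair*.

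**Proposition 2.** *A pair immersive up to walls on a closed manifold gives a Goursat distribution whose complete flag is homotopic to the flag of the coframe of the pair.*

**Proposition 3.** *On a closed manifold, every coframe $(\varepsilon,\gamma)$ with $\varepsilon$ contact is homotopic to the coframe of a pair immersive up to walls.*

Both are proved in Section 4. The walls will come from the following four-dimensional construction.

### 3.3 Plugs with prescribed boundary values

Let $B\subset\mathbb R^3$ be an open ball and $J$ an open interval with coordinate $s$.

**Definition 3.** A *plug* on $B\times J$ consists of a contact triple $\varepsilon$ and a function $\varphi$ such that

⋆ $\varepsilon=e$ and $\partial_s\varphi>0$ outside a compact set;

⋆⋆ $d\varphi$ is nonzero on $\ker\varepsilon$, except along finitely many circles with neighbourhoods $U\times S^1$ on which $\varepsilon=\varepsilon_X$ and $\varphi=\mathrm{const}+h$.

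**Lemma 3.** *For every compact interval $J'\subset J$ there is a plug with $\varphi=s$ outside a compact set, whose levels $\varphi=c$, $c\in J'$, are the slices $B\times\{c\}$ and are overtwisted.*

This plug is constructed in Appendix B.

**Proposition 4.** *Let $\varphi_0:B\times J\to(-a,a)$ satisfy $\partial_s\varphi_0>0$ outside a compact set. Then there is a plug $(\varepsilon,\varphi)$ such that $\varepsilon$ is homotopic to $e$ and $\varphi:B\times J\to(-a,a)$ is a modification of $\varphi_0$.*

Note that $\varphi_0$ may be larger at the entrance of a line $\{y\}\times J$ than at its exit.

*Proof.* **Step 1. Critical circles.** We modify $\varphi_0$ so that its critical set consists of circles near which it equals $\mathrm{const}+h$. None of the changes takes its values out of $(-a,a)$.

First make the function Morse. Its gradient has degree zero at infinity, so there are equally many critical points of even and of odd index.

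Near a minimum write the function as $\mathrm{const}+\varrho+w$, where $\varrho=x_1^2+x_2^2$ and $w=x_3^2+x_4^2$. Subtract $b(\varrho)\chi(w)$, where $\chi$ is a nonincreasing cutoff and $b\ge0$ is small and has small support. Choose $b$ so that $\varrho-b(\varrho)$ has negative derivative at $0$ and a single critical point, a nondegenerate minimum. The minimum of the function becomes a circle and a point of index 2. Treat the maxima likewise. All even indices are now equal to 2.

Match the odd points with the even ones. Join matched points by disjoint embedded paths that avoid the rest of the critical set. Take each path to consist alternately of arcs in levels and segments of gradient lines, beginning and ending with a level arc.

Traverse a path from its odd end. In a thin tube around each ascending segment, create a cancelling pair of indices 2 and 3. Around each descending segment, create a pair of indices 1 and 2. In both cases let the two critical values be the values at the ends of the segment. Within a tube, each new critical level is a 3-ball in which a circle or a pair of points has been collapsed. The new critical point can therefore be joined inside its level to the adjoining level arc.

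All isolated critical points now come in couples, of indices $(1,2)$ or $(2,3)$, joined by disjoint level arcs. Such an arc has a small neighbourhood bounded by two levels and by gradient lines. Apply (T4) to this neighbourhood, turning it upside down for a couple $(2,3)$. This replaces the couple by one critical circle and does not change the function near the boundary. Call the resulting function $\varphi$.

**Step 2. A triple that is contact near the circles.** Choose a vector field $Z$ equal to $\partial_s$ outside a compact set and to $\partial_\tau+X$ near each circle, with $Z\varphi>0$ off the circles. It has no zeros. Multiplication of $Z$ by the three imaginary quaternion units trivializes its normal bundle. This gives a triple $\varepsilon$ with kernel $Z$. After multiplication by a globally defined matrix function, it equals $e$ outside a compact set.

Along a circle, $\varepsilon$ and $\varepsilon_X$ differ by a loop in $GL_3(\mathbb R)$. Reflecting $x$ in the chart changes the component of this loop. Twisting the chart by a full rotation, in a coordinate plane where $h$ is definite, changes its class in $\pi_1=\mathbb Z_2$. Neither operation affects $h$, or the values of $Z$ on the circle. With suitable charts we can thus deform $\varepsilon$ to equal $\varepsilon_X$ near every circle, keeping its kernel.

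**Step 3. Overtwisted discs.** Call the components of the levels, with the circles removed, *sheets*. The triple is contact outside a compact set $K$ disjoint from the circles. Let $K^+$ be a compact neighbourhood of $K$, also disjoint from them.

Choose finitely many disjoint short segments of $Z$ whose interiors meet every sheet that meets $K^+$. Take each segment either inside $\operatorname{int}K^+$ or disjoint from $K$. Near the segments of the first kind, deform $\varepsilon$ within $K^+$ to be contact, keeping its kernel. After a gauge, each segment lies in a small box on which $\varepsilon=e$ and $\varphi=s$. Insert there the plug of Lemma 3, with $J'$ the range of the segment.

A path in a level can be rerouted around any of these boxes. Hence we have a new compact set $K$, disjoint from all circles, outside which $\varepsilon$ is contact, and every sheet meeting $K$ contains an overtwisted disc disjoint from $K$. We keep the name $Z$ for the kernel.

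**Step 4. Contact levels.** For each value $c$, enclose $K\cap\varphi^{-1}(c)$ in the interior of a compact 3-manifold $Q_c$ lying in the sheets. Choose it so that each component contains one of the above discs. The flow of $Z$ extends $Q_c$ to a product over a small interval of values. Over that interval, $K$ lies in the product and avoids its lateral boundary and the discs. Near these sets the flow preserves the contact structures of the levels.

Subdivide the range of $\varphi|_K$ so that each closed subinterval lies in the interior of one such interval. At the division values apply (T2a) in a small neighbourhood of $K$, and cut off the deformation in the nearby levels. Then apply (T2b) over each subinterval, one component at a time. The restriction of $\varepsilon$ to every sheet is now contact.

Extend the new $\alpha$ by $\alpha(Z)=0$. Then $\alpha\wedge d\alpha\ne0$, and the characteristic line of $\alpha$ is transverse to the sheets. Extend $\beta_1,\beta_2$ so that they vanish on this line. We have obtained a plug.

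**Step 5. The homotopy class.** The difference between $\varepsilon$ and $e$ lies in $\pi_4(SO(4))=\mathbb Z_2\oplus\mathbb Z_2$.

Take a copy of the plug and extend it to $\mathbb R^3\times\mathbb R$. Change its function outside a compact box, keeping $\partial_s\varphi>0$ there, so that it equals $s$ near infinity. Shrink this copy by a contact dilation of $\mathbb R^3$ and an affine change of $s$. Insert it into the original plug near a point where $\varepsilon=e$, using $\varphi$ as the fourth coordinate. The class is doubled, and so it vanishes. ∎

## 4 Proof of Theorem 1

Choose a coframe whose flag is that of $V_1,\dots,V_n$. By Proposition 1 and homotopy lifting, we may assume that its first three forms are a contact triple. Propositions 3 and 2 then give the theorem. It remains to prove these two propositions.

### 4.1 Easier part: from walls to Goursat flags

Near each wall trivialize the tower by (1). Change the fibre coordinates over $M$ by interpolating linearly between $\Phi$ near the walls and $\theta/(2\pi N)$ elsewhere. These maps are triangular diffeomorphisms. The new $v_{m,\theta}$ is still periodic, hence bounded. Near a wall it vanishes on $T\Sigma$ and sends $Z$ to a field $v(\theta)$ satisfying (2). Fix $C>\sup|v(\theta)|$.

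Consider one wall. For small $\eta>0$ the map
$$\Psi(c,u)=\sigma(u)+c\,\nu(u)$$
immerses $\mathcal N=[-\eta,\eta]\times\Sigma$ in $\mathbb R^k$. We coorient the hypersurfaces $\{c\}\times\Sigma$ by increasing $c$.

**Lemma 4.** *For every large $T$ there is an isotopy $\Lambda_\lambda$, $0\le\lambda\le1$, of $\mathcal N$, starting at the identity and supported in $|c|<\eta/4$, such that $v$ points strictly to the negative side of $T\Psi\Lambda_1(\{0\}\times\Sigma)$.*

*Proof.* For large $T$, each point with $|c|\le\eta/2$ has a neighbourhood that $T\Psi$ maps diffeomorphically onto a ball of radius $10\sqrt k$ centred at its image. On this ball $c$ is a function of $\theta$ with gradient $\nu/T$, and $\nu$ varies by $O(1/T)$.

Choose a small $\delta_0>0$ such that (2) holds whenever $|\theta_j-m|\le\delta_0$. Let $\rho$ be supported in $[-\delta_0,1+\delta_0]$, equal to 1 on $[\delta_0,1-\delta_0]$ and monotone on either side, with integer translates summing to 1. For $m\in\mathbb Z^k$ put
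$$a_m=\max\{c(m'):m'\in2\mathbb Z^k,\ |m'-m|_\infty\le1\},\qquad
\tilde c(\theta)=\sum_m a_m\prod_j\rho(\theta_j-m_j).$$
The formula is local. It defines a function on $\{|c|\le\eta/2\}$ with $\tilde c-c=O(1/T)$.

If $m_j$ is odd, then $a_m$ does not increase when $m_j$ is replaced by $m_j\pm1$. Thus $\partial_j\tilde c\le0$ near even values of $\theta_j$, $\partial_j\tilde c\ge0$ near odd values, and $\partial_j\tilde c=0$ elsewhere. By (2),
$$v\tilde c<0\quad\text{wherever }d\tilde c\ne0.$$

Next, if $c$ is monotone in $\theta_j$ on the ball, then $a_m$ is monotone in $m_j$ in the same sense, and so is $\tilde c$ in $\theta_j$. Let $\zeta$ be an odd function that vanishes near 0, is nonnegative on $[0,1]$, and is positive on $[1/\sqrt k,1]$. For large $T$ the field $\xi=\sum\zeta(\nu_j)\partial_{\theta_j}$ on $\mathcal N$ satisfies
$$\xi c>0,\qquad\xi\tilde c\ge0.$$

Take a regular value $c_0=O(1/T)$ of $\tilde c$ and put
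$$c'=(1-\mu)(\tilde c-c_0)+\mu c.$$
For small $\mu>0$ we have $vc'<0$ on the zero set of $c'$. This set lies in $|c|=O(1/T)$. Since $\xi c'>0$, it meets each line of $\xi$ exactly once, transversally. Sliding $\{0\}\times\Sigma$ onto it along $\xi$ gives the isotopy. ∎

*Proof of Proposition 2.* Away from the walls we take $\vartheta=Tf$. Near a wall we need a cutoff that is constant along $X$.

For small $\eta$ there is a compactly supported function
$$\chi:U\cap\{|h|\le\eta\}\to[0,3]$$
with $X\chi=0$ and $\chi=3$ near the origin. Indeed, take a radial bump function. Near the spherical shell where it varies, replace its value at a point by its value at the nearby point of the same $X$-line on $\{h=0\}$.

Let $m_0>0$ be a lower bound for $Xh$ on the part of $\operatorname{supp}\chi$ where $\chi<3$ or $|h|\ge\eta/4$. These choices do not involve $T$. Now fix $T$ so large that:

- Lemma 4 applies at every wall;
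- $Tm_0/2>C$ at every wall;
- the segment from $T\,df|_F$ to $\nabla(Tf)$ consists of isomorphisms outside the sets $\{|h|<\eta,\ \chi>0\}$.

Put $\Psi_\lambda=T\Psi\Lambda_\lambda$. The normal component of $\partial_c\Psi_\lambda$ has a positive lower bound $a_T$. It equals $T$ when $\lambda=0$ or $|c|\ge\eta/4$. Choose $0<\delta<\eta/4$ such that $v$ points to the negative side of $\Psi_1(\{c\}\times\Sigma)$ for $|c|\le\delta$.

Let $\lambda(t)$ equal 0 for $t\le1$ and 1 for $t\ge2$. Choose a smooth family $\iota_t$, $0\le t\le3$, of diffeomorphisms of $[-\eta,\eta]$, equal to the identity for $t=0$ and near the ends, with these properties:

1. $\iota_t'(c)\le2$ if $t\le1$ or $|c|\ge\eta/4$.
2. $\iota_t'(c)<a_Tm_0/C$ if $t\ge1$ and $|c|\le\eta/4$, except possibly where both $t\ge2$ and $|c|\le\delta$.
3. $\iota_3([-\delta,\delta])\supset[-\eta/4,\eta/4]$.

To obtain such a family, take $\iota_1=\iota_2$ with very small slope on $|c|\le\eta/4$. Take $\iota_3$ of the same kind but steep inside $|c|<\delta$, and interpolate convexly.

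On $\{|h|\le\eta\}$ define
$$\vartheta(p,\tau,u)=\Psi_{\lambda(\chi(p))}(c,u),\qquad c=\iota_{\chi(p)}^{-1}(h(p)).\tag{3}$$
This joins smoothly with $Tf$. On $T\Sigma$ the map $\nabla\vartheta$ is the differential of an immersion. Since $X\chi=0$,
$$\nabla\vartheta(Z)=\frac{Xh}{\iota_\chi'(c)}\,\partial_c\Psi_\lambda-v.$$

We claim that the normal component of this vector is positive. If $\chi\ge2$ and $|c|\le\delta$, the first term contributes a nonnegative amount and the second a positive one. At all other points of $\operatorname{supp}\chi$ we have $Xh\ge m_0$, by property 3. There the first term contributes more than $C$, by property 1 or 2. Thus $\nabla\vartheta$ is invertible everywhere, and Lemma 1 applies.

Finally, replacing $\chi$ by $t\chi$ in (3), with $0\le t\le1$, deforms the immersions of $\Sigma$ back to those given by $Tf$. Sending $Z$ to their positive side is a convex condition. Hence $(\varepsilon,\nabla\vartheta)$ is homotopic to the coframe of the pair. ∎

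### 4.2 Harder part: construction of the walls

A *shell* is an open set $Y\times(0,1)\times\Sigma$ in a chart $\mathbb R^3\times\mathbb R^k$ on which $\varepsilon$ equals $e$ up to gauge. Here $Y\subset\mathbb R^3$ is open and $(0,1)\times\Sigma$ is an annulus in $\mathbb R^k$. A pair $(f,\gamma)$ on $M$ is holonomic where $\gamma=df|_F$.

**Lemma 5.** *After a homotopy of $\gamma$, there are a map $f$ and finitely many disjoint shells such that $(f,\gamma)$ is holonomic outside a compact subset of the shells, and $\gamma=df$ on $T\Sigma$ inside them.*

*Proof.* Cover $M$ by finitely many products $Y_0\times W$ of closed cubes lying in such charts. Start with $f=0$ and treat these products in turn. Suppose the conclusion holds near a compact set $A$ containing the earlier products and the earlier shells.

Take a cube $Y_1$ slightly larger than $Y_0$. Subdivide $Y_1$ and $W$ so finely that the conclusion holds near every product $I\times I'$ of small cubes that meets $A$. Keep the pair fixed near these products. By (T1), applied cell by cell, make it holonomic near all the remaining cells whose factor in $\mathbb R^k$ has dimension less than $k$.

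Fix a $k$-cube $I'$. Let $Y$ be the interior of $Y_1$ minus the cubes $I$ for which $I\times I'$ meets $A$. Choose closed balls $P\subset\operatorname{int}P'$ inside $\operatorname{int}I'$, so large that the pair is holonomic near $\overline Y\times(I'\setminus\operatorname{int}P)$. By (T1), make it holonomic first near $(\overline Y\cap Y_0)\times P$ and then near $\overline Y\times\partial P$. Both deformations can be supported in a compact subset of $Y\times\operatorname{int}P'$.

The set $Y\times(\operatorname{int}P'\setminus P)$ is a new shell. It is disjoint from $A$, and the pair is holonomic in it outside a compact set. Apply (T1) to its spheres, with parameters in $Y\times(0,1)$, to get $\gamma=df$ on $T\Sigma$. Doing this for every $I'$ completes the inductive step. ∎

*Proof of Proposition 3.* Apply Lemma 5 and shrink the shells slightly. The charts are contractible, so after a homotopy of gauges $\varepsilon=e$ on each shell.

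In a shell write $f(y,s,u)=\sigma_{y,s}(u)$. Let $\nu_{y,s}$ be the unit normal on the side of $\gamma(\partial_s)$. There is $a>0$ such that for $|g|<a$ all the maps $\sigma_{y,s}+g\nu_{y,s}$ are immersions with the same normals. Call the normal component of the velocity of a path of immersions its *speed*. The speed of $s\mapsto\sigma_{y,s}$ is positive outside the interior of some compact set $Y_1\times[s_0,s_1]$.

**Claim.** The family can be deformed, through families of immersions and with compact support, so that its speed is positive outside compact subsets of finitely many disjoint boxes $B\times J$. On each box the new family is $\sigma+\varphi_0(y,s)\nu$, where $\sigma$ is one fixed member of the original family and $|\varphi_0|<a$.

To prove the claim, choose a compactly supported function $b\ge0$ on $Y$ such that the speed plus $b$ is positive for $s_0\le s\le s_1$. Choose a cutoff $b_1:Y\to[0,1]$ with compact support, equal to 1 near $\operatorname{supp}b$. Choose $c>0$ such that the speed plus $b-cb_1$ is still positive. Divide $[s_0,s_1]$ into intervals of length $\eta$, where $\eta(\max b+c)<a$. Over each interval $[s,s+\eta]$ replace the path by the following three paths in succession.

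(i) Follow
$$\sigma_{y,s+t}+t(b-cb_1)\nu_{y,s+t},\qquad0\le t\le\eta.$$
The speed is positive. The path ends at $\sigma_y+g\nu_y$, where $\sigma_y=\sigma_{y,s+\eta}$ and $g=\eta(b-cb_1)$.

(ii) Cover $\operatorname{supp}b$ by $q$ families of open balls of a small radius $\delta$, with $q$ independent of $\delta$. Arrange that in each family the doubled balls are disjoint and lie in $\{b_1=1\}$. Write $b=b^1+\dots+b^q$, where $b^i\ge0$ has compact support in the balls of the $i$-th family.

For $i=1,\dots,q$ proceed as follows, with $g$ denoting the current coefficient. Take a homotopy $r_t:Y\to Y$, supported in the doubled balls, from the identity to a map that collapses each ball to its centre, with $|\partial_tr_t|\le2\delta$. Follow
$$\sigma_{r_t(y)}+(g+C_1\delta t\,b_1)\,\nu_{r_t(y)},\qquad0\le t\le1.$$
The speed is nonnegative for a constant $C_1$ independent of $\delta$. Pause, lower the coefficient by $\eta b^i$, and pause again. Then run $r_t$ backwards, once more adding $C_1\delta b_1$ to the coefficient.

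Negative speed occurs only during the lowering, over a compact subset of the balls. At that time the underlying immersion is constant on each ball.

(iii) The coefficient is now $(2qC_1\delta-\eta c)b_1$, which is nonpositive for small $\delta$. Raise it to zero.

Parametrize the concatenation smoothly. Outside $\operatorname{supp}b_1$ it is a nondecreasing reparametrization of the original path. We cut this reparametrization off in $y$ by convex interpolation with the identity. The speed is now nonnegative off compact subsets of the boxes found in (ii).

To make it positive there, add $b_2(y,s)$ times the normal, where $b_2$ is compactly supported, is $C^1$-small, and has $\partial_sb_2>0$ on the compact set where changes were made. The final family has the form $\sigma_{r(y,s)}+g(y,s)\nu_{r(y,s)}$, with $r$ homotopic to the identity and $|g|<a$. This proves the claim.

On each box the speed is $\partial_s\varphi_0$, so Proposition 4 provides a plug $(\varepsilon,\varphi)$. On $B\times J\times\Sigma$ use the pullback of this $\varepsilon$ and the map
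$$f=\sigma+\varphi\nu.$$
The leaves are now spanned by $T\Sigma$ and the kernel line $Z$ of the plug, and $df(Z)=(Z\varphi)\nu$. Thus the pair is immersive up to walls, the walls being the products of the critical circles with $\Sigma$.

The triple of each plug is homotopic to $e$, and the immersions of $\Sigma$ have changed by regular homotopies. Throughout these homotopies, send the oriented kernel line in $Y\times(0,1)$ to the positive normal. This gives the required homotopy of coframes. Proposition 3, and with it Theorem 1, is proved. ∎

## A Proof of Proposition 1

We first turn homotopies of contact triples in dimension 4 into contact triples in dimension 5. The group-theoretic argument is the one Thurston used to fill holes; see [19, 23].

Let $Y$ be diffeomorphic to $\mathbb R^3$ and let $e_Y$ be any contact triple on it. Let $\psi_s$, $0\le s\le1$, be a compactly supported contact isotopy from the identity, stationary near the ends, with velocity field $X_s$. Then
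$$\varepsilon_\psi=e_Y-e_Y(X_s)\,ds$$
is a contact triple on $Y\times[0,1]$.

A *filling* of $\psi$ is a contact triple on $Y\times[0,1]^2_{s,t}$ that equals $\varepsilon_\psi$ near $t=1$, and equals $e_Y$ near the other three sides and outside a compact set. It is *tame* if it is homotopic, relative to these regions, to a triple restricting to $e_Y$ on $TY$. Triples of the latter kind form a convex set.

**Lemma 6.** *Every such isotopy has a tame filling.*

*Proof.* A homotopy $\psi_{s,t}$ with fixed ends and velocities $X,X'$ gives the contact triple $e_Y-e_Y(X)ds-e_Y(X')dt$. So the existence of a tame filling depends only on the class of $\psi$ in the universal covering group $\widetilde{\mathcal G}$ of (T7). Tame fillings can be concatenated in $s$, reflected in $s$, and conjugated by contactomorphisms up to gauge. The classes having one therefore form a normal subgroup $\mathcal H$.

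Take a compactly supported isotopy of $\mathbb R^2$ whose end has infinite order. Put its trace on the side $t=1$ of $\mathbb R^2\times[0,1]^2$ and the product foliation on the other sides. By (T6) these data extend to a foliation of codimension 2 that is a product outside a compact set.

The bundle of rays in its normal bundle is trivial relative to the boundary, because $H^2_c(\mathbb R^4)=0$. It carries the hyperplane field pulled back from the contact manifolds of rays tangent to the local leaf spaces. Now $\mathbb R^2\times S^1$, with this contact structure, is $J^1(S^1)$. Its relatively compact parts embed in $Y$ near a Legendrian knot. The plane bundle can be framed relative to the boundary, because $H_c^2(\mathbb R^5)=0$. We obtain a filling of a contact isotopy of $Y$ whose end has infinite order.

The obstruction to tameness is additive under concatenation and lies in $\pi_5(SO(5)/SO(2))=\mathbb Z_2$. Hence the square of this isotopy belongs to $\mathcal H$. By simplicity, $\mathcal H$ projects onto the identity component of the contactomorphism group. So $\widetilde{\mathcal G}/\mathcal H$ is a quotient of the fundamental group of that component and is abelian. By perfectness it is trivial. ∎

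**Lemma 7.** *Let $\varepsilon_t$ be a path of contact triples on a 4-manifold $N$, constant outside a compact set and near $t=0,1$. Regard it as a triple on $N\times[0,1]$ annihilating $\partial_t$. Then it is homotopic, relative to these regions, to a contact triple.*

*Proof.* The assertion is unaffected by gauges and by homotopies of the path with fixed ends, and it passes to concatenations. In dimension 4 the condition $\alpha\wedge d\alpha\ne0$ is open. We may therefore replace the path $\alpha_t$ by short linear segments. We split each increment by a partition of unity subordinate to flow boxes, which persist under small perturbations.

This leaves a path supported in one box $Y\times[0,1]_s$, with $\varepsilon_0=e_Y$ and with all slices $Y\times\{s\}$ contact for every $t$.

The kernel lines of $\varepsilon_t$ are graphs $s\mapsto\phi^t_s(y)$, where $\phi_0^t=\phi_s^0=\mathrm{id}$. The maps $\phi_1^t$ are contactomorphisms of $Y$. Put $\psi^t_s=\phi_1^{t\rho(s)}$, where $\rho$ goes from 0 to 1 and is constant near the ends. Then
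$$\Theta_t(y,s)=\bigl(\phi_s^t(\psi_s^t)^{-1}y,\ s\bigr)$$
is an isotopy supported inside the box. It carries $\varepsilon_{\psi^t}$ to $\varepsilon_t$ up to gauge.

For the path $\varepsilon_{\psi^t}$ the assertion is Lemma 6. Transport the result by $(p,t)\mapsto(\Theta_t(p),t)$. The transported path differs from $\varepsilon_t$ only by a gauge and by $dt$-components, and the latter can be removed linearly. ∎

*Proof of Proposition 1.* By (T5), the given triple is homotopic to $e$ composed with the regularized differential of a wrinkled map $g$. Off the wrinkles, $g^*e$ is a contact triple. We treat one wrinkle.

Let $Y$ be an open ball slightly larger than $\Delta$. Take small numbers $0<t_0<t_1$ and put $N=Y\times(-2t_1,2t_1)$. The map
$$G(y,z,s)=\bigl(y,\ z^3+3(|y|^2-1)z+s\bigr)$$
is a submersion on $N$. Let $\varepsilon^1$ be the pullback by $G$ of the contact triple of the target. Let $\varepsilon^R$ be obtained from it by increasing the $z$-derivative until it is positive on $Y\times\{0\}$. All modifications will be supported in $Y\times(-t_0,t_0)$.

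The restriction of $\varepsilon^R$ to $Y\times\{0\}$ is a triple, contact outside a compact set. Make it contact by (T2a). A 1-form with contact restriction to this slice has, near the slice, a characteristic line transverse to it. So the triple can be made contact near the slice. Extend by (T3) to a contact triple $\varepsilon^0$ on $N$. It is homotopic to $\varepsilon^R$ through triples that are invertible on $T(Y\times\{0\})$.

Follow this homotopy by the segment from $\varepsilon^R$ to $\varepsilon^1$. The segment consists of triples, because the $s$-derivative of $G$ is unchanged. By (T3) and Lemma 7, the resulting path is homotopic to a contact triple $\varepsilon$ on $N\times\mathbb R_t$. It equals $\varepsilon^0$ for $t\le t_0$, and it equals $\varepsilon^1$ for $t\ge t_1$ or $|s|\ge t_0$.

Pull $\varepsilon$ back by
$$P(y,z,x)=\bigl(y,z,Q(x),|x|^2\bigr).$$
The three forms remain independent:

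- For $|x|^2\le t_0$, either $dQ\ne0$, or $x=0$ and $\varepsilon^0$ is invertible on $T(Y\times\{0\})$.
- For $|x|^2>t_0$ and $|Q|<t_0$, the map $P$ is a submersion, because $|Q|<|x|^2$.
- For $|Q|\ge t_0$, the pullback is $g^*e$ at a point with $x\ne0$.

So $P^*\varepsilon$ is a contact triple, equal to $g^*e$ outside a compact neighbourhood of $\Delta$.

The same three cases apply while $\varepsilon$ is deformed back to the path $\varepsilon^0\to\varepsilon^R\to\varepsilon^1$. They also apply while the first part of that path is contracted to $\varepsilon^R$. The final pullback is $e$ composed with a regularized differential of $g$. The homotopy class is therefore unchanged. ∎

## B A concrete plug with overtwisted levels

We prove Lemma 3. The construction uses the circle-invariant contact forms of Lutz [15] and the contact handles of Giroux [12]. The pair of handles below is a bypass in the sense of Honda [13].

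Every relatively compact part of $(\mathbb R^2\times S^1,\ dz-y\,d\tau)$ embeds in $B$ near a Legendrian unknot of rotation number zero. It suffices to make an $S^1$-invariant modification on $P\times S^1$, where $P=\mathbb R^2\times J$. Write
$$\alpha=\omega-H\,d\tau,$$
with $\omega$, $H$ and $\varphi$ defined on $P$. Initially $\omega=dz$, $H=y$ and $\varphi=s$. A regular level of $\varphi$ in $P\times S^1$ is contact exactly when
$$\Omega(\omega)=H\,d\omega+\omega\wedge dH$$
is an area form on the corresponding level surface in $P$. We orient the initial level surfaces, and those of the models, by this form.

**The functions.** The first form of $\varepsilon_{X_2}$ has the above shape, with $H=z+xy$. The surface $\Gamma=\{H=0\}$ contains the $x$-axis and meets the $(y,z)$-plane in a line. Since $X_2$ is tangent to $\Gamma$, this surface is transverse to the levels of $h_2$ off the origin. Thus $(X_2,h_2)$ describes a 1-handle attached at two points of $\Gamma$. Likewise $(-X_2,-h_2)$ describes a 2-handle attached along a curve that crosses $\Gamma$ twice.

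Start from a level $\mathbb R^2$, on which $\Gamma$ is a line. Attach the 1-handle, respecting orientations and the sign of $H$. On the next level $\Gamma$ consists of a line and a circle, and the circle meets the belt circle of the handle once. Perturb this circle to a curve that crosses it twice, and attach the 2-handle along that curve.

The two handles cancel smoothly. The following level is again a plane, on which $\Gamma$ consists of a line and at least one closed curve. Keep this level unchanged over $J'$, and then attach the mirror image of the two handles. Reversing $\tau$ identifies the mirror of the model $(X,h)$ with $(-X,-h)$. We obtain functions $\varphi$ and $H$ on $P$ that are standard outside a compact set.

**The form.** Prescribe $\omega$ by the models near the four critical points, and put $\omega=dz$ outside a compact set.

Over $J'$, take an innermost closed curve of $\Gamma$ in the level. Choose polar coordinates $(r,\phi)$ on a slightly larger disc $\{r\le\pi\}$, in which the curve is $r=\pi/2$. Near this disc take
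$$H=\pm\cos r,\qquad\omega=\pm r\sin r\,d\phi,$$
with signs matching $H$ and the orientation. Then $\{r\le\pi,\ \tau=\mathrm{const}\}$ is an overtwisted disc.

Extend $\omega$ arbitrarily. The inequality $\Omega(\omega)>0$ can fail only on a compact set that misses the critical points and these discs. Each level surface, with its critical point or its disc removed, is connected and meets $\Gamma$. So every point of this compact set lies on an arc in that part of its level which crosses $\Gamma$ exactly once.

Near the arc choose coordinates $(u,w)$ on the level with $H=gu$ and $g>0$. Take bump functions $\rho(u),a(w)\ge0$ with $u\rho'\le0$. Then
$$\Omega\bigl(g\rho(u)a(w)\,dw\bigr)=g^2(u\rho'-\rho)\,a\,du\wedge dw.$$
With the appropriate sign this is nonnegative everywhere, and we can make it positive at the given point. Extend the form to nearby levels with a cutoff in $\varphi$. Since $\Omega$ is linear, adding large multiples of finitely many such forms gives $\Omega>0$ off the critical points.

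**The triple.** The contact plane bundle is pulled back from $P\cong\mathbb R^3$. Its invariant coframes near the four circles and near infinity therefore extend. The coframe $(d\tau,dy)$ at infinity is homotopic to that of $e$, because the rotation number is zero. A gauge that is trivial near the circles makes the two agree. This completes the plug. ∎

## C Proof of Lemma 2

**The zeros.** Let $X^{(i)}$ be the $i$-th prolongation of $X$. Suppose that
$$[X^{(i)},A_i]=-\lambda_iA_i-\kappa_iB_i,\qquad[X^{(i)},B_i]=-\mu_iB_i,$$
with coefficients depending only on $\theta_1,\dots,\theta_i$. This holds for $i=0$, with $\kappa_0=0$ and $(\lambda_0,\mu_0)$ equal to $\pm(1,\sqrt2)$ or $\pm(-1,2)$.

Write $c=\cos\theta_{i+1}$ and $s=\sin\theta_{i+1}$. Invariance of $E_{i+1}$ gives
$$v_{i+1}=c\bigl(\kappa_ic+(\mu_i-\lambda_i)s\bigr),$$
$$\lambda_{i+1}=\lambda_ic^2+\kappa_ics+\mu_is^2,\qquad
\mu_{i+1}=\frac{\partial v_{i+1}}{\partial\theta_{i+1}},\qquad
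\kappa_{i+1}=A_{i+1}v_{i+1}.$$
So $v^{(i)}=(v_1,\dots,v_i)$ is a vector field on $T^i$.

Over a point where $\lambda_i\ne\mu_i$, the function $v_{i+1}$ has four simple zeros on the circle. At these zeros,
$$(\lambda_{i+1},\mu_{i+1})=(\mu_i,\lambda_i-\mu_i)\quad\text{or}\quad(\lambda_i,\mu_i-\lambda_i).$$
Both substitutions preserve rational independence, and both preserve the property of having opposite signs. Either property implies $\lambda\ne\mu$. By induction, $v^{(i)}$ has finitely many zeros, and over each of them $v_{i+1}$ has four simple zeros.

**Lyapunov functions.** We show that there is a function $\ell_i$ on $T^i$ with
$$v^{(i)}\ell_i\ge\mathrm{const}\cdot d_i^2,$$
where $d_i$ is the distance to the zero set and the constant is positive. Start with $\ell_0=0$.

For each zero $z$ of $v^{(i)}$, the function $w=v_{i+1}(z,\cdot)$ changes sign. Hence there is a function $\ell^z$ on the circle whose derivative is $w$ times a positive function. Take cutoffs $\chi_z$ on $T^i$ with disjoint supports, equal to 1 near $z$, and put
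$$\ell_{i+1}=K\ell_i+\sum_z\chi_z\ell^z.$$
Near the fibre over $z$, its derivative along $v^{(i+1)}$ is at least
$$c_1Kd_i^2+c_2w^2-c_3d_i|w|,$$
with positive constants independent of $K$. Away from these fibres the term $Kv^{(i)}\ell_i$ dominates. A large $K$ gives the claim.

**Transverse graphs.** We find $g:T^i\to\mathbb R$ with
$$v_{i+1}(\theta,g(\theta))-v^{(i)}g>0.\tag{4}$$
For each zero $z$ choose $\theta_z$ with $v_{i+1}(z,\theta_z)>0$. Choose $\delta>0$ and small neighbourhoods $N_z\subset\{\chi_z=1\}$ such that $v_{i+1}>0$ on $N_z\times[\theta_z-\delta,\theta_z+\delta]$. Take $N_z$ so small that $\ell_i(N_z)$ stays away from the values of $\ell_i$ at the zeros, other than $\ell_i(z)$. Put
$$C_2=\sup|v_{i+1}|+2\pi\sum_z\sup|v^{(i)}\chi_z|.$$

Choose $K$ with $Kv^{(i)}\ell_i>C_2$ off the sets $N_z$. Take a small $r\le\delta/(2K)$. Then choose a large $K'\ge K$ with $K'v^{(i)}\ell_i>C_2$ on each set $N_z\cap\{|\ell_i-\ell_i(z)|\ge r\}$.

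Let $\varkappa:\mathbb R\to\mathbb R$ satisfy $K\le\varkappa'\le K'$. Require $\varkappa'=K$ within distance $r$ of the values $\ell_i(z)$, and $\varkappa'=K'$ at distance more than $r+\delta/(2K')$ from them. Put
$$g=-\varkappa\circ\ell_i+\sum_zc_z\chi_z,$$
where $c_z\in[0,2\pi)$ is chosen so that $g(z)\equiv\theta_z\pmod{2\pi}$.

At each point, either $\varkappa'(\ell_i)\,v^{(i)}\ell_i>C_2$, or the point lies in some $N_z$ and $|g-g(z)|\le\delta$. In both cases (4) holds. Denote this function by $g^+$. The same construction, with $+\varkappa$ and with $v_{i+1}(z,\theta_z)<0$, gives a function $g^-$ satisfying the opposite strict inequality.

**The coordinates.** Consider the graphs
$$\theta_{i+1}=g^++2\pi Nm\quad(m\text{ even}),\qquad
\theta_{i+1}=g^-+2\pi Nm\quad(m\text{ odd}).$$
For large $N$ they are disjoint and ordered by $m$. Choose $\Phi_{i+1}$ of the stated form, equal to $m$ on the $m$-th graph. Then (4) and its opposite give (2). ∎
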